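# Zygmund's conjecture for tame two-parameter families in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximal operator over boxes in $\mathbb R^n$ with sides $\phi_1(s,t),\dots,\phi_n(s,t)$ has weak type $L\log L$, for every $n$, when the $\phi_i$ are nondecreasing and tame (for example monomials, polynomials or exp-log expressions). This settles Zygmund's conjecture for two-parameter dilation groups. We prove the same endpoint for the associated Ricci–Stein singular integrals. For monomial or polynomial sides in any number $k$ of parameters we prove the sharp $L^p$ bound $O((p')^k)$.

## 1. Introduction

For $\mathcal S\subset(0,\infty)^n$, let $M_{\mathcal S}f(x)$ be the supremum of the averages of $|f|$ over open axis-parallel boxes that contain $x$ and whose vector of side lengths lies in $\mathcal S$. Put $\Psi_\alpha(u)=u\log^\alpha(e+u)$. An operator $T$ has *weak type $L\log^\alpha L$* if
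$$|\{|Tf|>\lambda\}|\le C\int\Psi_\alpha(|f|/\lambda)\qquad(\lambda>0).$$
Zygmund conjectured that $M_{\mathcal S}$ has weak type $L\log^{k-1}L$, whatever $n$ is, when the sides are nondecreasing functions of $k$ parameters.

### Previous results

- The exponent $n-1$ always works [JMZ], and the conjecture holds for $k=1$ [Zy].
- Córdoba [Co] proved it for the sides $(s,t,\phi(s,t))$ in $\mathbb R^3$. Rey [Re] recently gave a new proof of the dyadic case.
- Soria [So] disproved the general statement for $k=2$, $n=3$, using specially constructed functions.
- Martikainen [Ma] recently proved it for the sides $(s_1,\dots,s_{n-1},\phi(s_1,\dots,s_{n-1}))$, where the exponent is $n-2$. He also proved the $L^p$ bound $O((p')^{n-1})$ for dyadic antichains, extending Rey's planar theorem, and treated families related to Soria's.
- Singular integrals adapted to multiparameter dilations are bounded on $L^p$ for $1<p<\infty$ [RS]. For the Zygmund dilations $(s,t,st)$, Fefferman and Pipher [FP] bounded their multipliers by $O(p^{5/2})$ as $p\to\infty$. Li and Wu [LW] recently obtained the sharp $O(p^2)$, which extrapolates to an $L\log^2L$ estimate.

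Soria's example leaves open the case of explicit side lengths, in particular that of monomials, which describe the dilation groups of [RS]. For the sides
$$s,\ t,\ st,\ s^2t,\ \dots,\ s^{n-2}t,$$
Martikainen's theorem gives the exponent $n-2$, while the conjecture predicts $1$. I know of no earlier proof of this prediction, even for $n=4$.

### New results

Call a finite family of functions *tame* if it is definable in an o-minimal expansion of the real field. This includes all functions built from constants, arithmetic operations, real powers, $\exp$, $\log$, $\max$ and $\min$ [Wi].

**Theorem 1.** Let $\phi_1,\dots,\phi_n:(0,\infty)^2\to(0,\infty)$ be tame and nondecreasing in the second variable. Then the maximal operator over boxes with sides $\phi_1(s,t),\dots,\phi_n(s,t)$ has weak type $L\log L$.

This follows from an order-theoretic result. Call $A\subset\mathbb R^n$ *single-crossing* if there are no $v,v'\in A$ and $i<j<l$ with $v_i>v_i'$, $v_j<v_j'$ and $v_l>v_l'$. Equivalently, each difference $v-v'$ changes sign at most once.

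**Theorem 2.** If $\mathcal S$ is single-crossing, then $M_{\mathcal S}$ has weak type $L\log L$, with a constant depending only on $n$.

Córdoba's theorem is the case $\mathcal S=\{(s,\phi(s,t),t)\}$.

Next let $\ell_1,\dots,\ell_n$ be linear forms spanning $(\mathbb R^2)^*$ that are all nonnegative at some nonzero vector. Put $\delta_zx=(2^{\ell_l(z)}x_l)_{l\le n}$. Let $(\psi_z)_{z\in\mathbb Z^2}$ be a bounded family of Schwartz functions such that
$$\int\psi_z(x)\prod_{l\notin J}dx_l=0\quad\text{whenever }\{\ell_l:l\in J\}\text{ does not span.}\tag{1}$$
For the Zygmund dilations this is the usual condition that the integral in any two variables vanishes.

**Theorem 3.** For finite $Z\subset\mathbb Z^2$, convolution with $\sum_{z\in Z}(\det\delta_z)\,\psi_z\circ\delta_z$ has weak type $L\log L$, uniformly in $Z$.

The last theorem needs no monotonicity. Write $p'=p/(p-1)$.

**Theorem 4.** Let $1\le k\le n$. Suppose $\log\mathcal S$ lies within bounded distance of a finite union of $k$-dimensional affine subspaces. This holds if the sides are monomials with real exponents, or polynomials, in $k$ parameters. Then
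$$\|M_{\mathcal S}\|_{L^p\to L^p}\le C(p')^k\qquad(1<p<\infty).$$
Moreover, $M_{\mathcal S}$ maps $L\log^kL$ to $L^1_{\rm loc}$ and has weak type $L\log^kL$.

Section 7 shows that Theorem 1 is sharp for every two-parameter group it covers, and that $(p')^k$ is sharp for every $k$-parameter group. The weak exponent $k$ is sharp for every volume-preserving group. For $k\ge3$ I do **not** prove the conjectured weak exponent $k-1$ for increasing monomials. Theorem 4 gives $k$, which improves on $n-2$ when $n\ge k+3$.

### Method and credit

The splitting into types has an analogue in the work of Fu, Li, Liang, Wang and Wu [FLLWW]. They lift a twisted structure to a product with more parameters. They then split it into finitely many *types*, each an ordinary product structure in two of the three directions.

I make a similar splitting in the space of logarithmic scales. A $k$-parameter family is placed in the full $n$-parameter dyadic product. Its averages are then split into types, one for each choice of $k$ coordinates, as in (3) and (8) below. No theorem of [FLLWW] is needed.

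The additional ingredient for $k=2$ is an entropy estimate that controls all types together. Its counting argument is modelled on Lovász's lemma on halving lines [Lo]. Lemma 5 is a version of a fact about strongly separated sets [LZ]. The square-function and absorption scheme in Section 6 parallels that of [Ma].

## 2. Dyadic notation

Fix a dyadic grid in each coordinate. Let $E^i_a$ average in $x_i$ over the grid intervals of length $2^{-a}$. Put $D^i_a=E^i_{a+1}-E^i_a$ and $M^if=\sup_aE^i_a|f|$, so that $\|M^i\|_{p\to p}\le p'$. For $v\in\mathbb Z^n$ and $A\subset\mathbb Z^n$, put
$$E_v=\prod_iE^i_{v_i},\qquad \mathcal M_Af=\sup_{v\in A}E_v|f|.$$
We say that $E_v$ averages over the boxes of *generation* $v$.

Consider the two grids $\{2^{-a}([0,1)+m+(-1)^a\theta):a,m\in\mathbb Z\}$ with $\theta\in\{0,1/3\}$. An interval of length at most $2^{-a}/4$ lies in an interval of length $2^{-a}$ from one of them. Hence $M_{\mathcal S}f$ is at most $8^n$ times the maximum, over $2^n$ product grids, of $\mathcal M_Af$, where
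$$A=\{(\lfloor-\log_2 4r_i\rfloor)_{i\le n}:r\in\mathcal S\}.\tag{2}$$

Single-crossing is preserved by applying nondecreasing functions to all coordinates, or nonincreasing functions to all coordinates. So $A$ is single-crossing if $\mathcal S$ is. By monotone convergence, it suffices to prove bounds that are uniform over finite subsets of $A$.

## 3. Proof of Theorem 2

### 3.1. Sweeps

Let $A\subset\{-N,\dots,N\}^n$ be single-crossing. A *step* is a pair $(i,a)$ with $1\le i\le n$ and $-N\le a<N$. Its *direction* is $i$. Let $S_v$ be the set of steps $(i,a)$ with $a<v_i$.

A *path* is an ordering of all steps in which $(i,a)$ always precedes $(i,a+1)$. Its initial segments have the form $S_v$, and we say that it *visits* these points $v$. Let $\gamma_0$ be the path that takes all steps of direction $1$, then all steps of direction $2$, and so on.

A *swap of type $(i,j)$*, where $i<j$, replaces two consecutive steps $(i,a),(j,b)$ by $(j,b),(i,a)$. Its *base* is the point $w$ visited just before these two steps, so $(w_i,w_j)=(a,b)$. A *sweep* is a finite sequence of paths that starts at $\gamma_0$ and proceeds by swaps.

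Given a sweep, let $B$ be the set of all visited points and $W_{ij}$ the set of bases of swaps of type $(i,j)$. A swap is never undone. In particular, $w\mapsto(w_i,w_j)$ is injective on $W_{ij}$.

**Lemma 5.** There is a sweep with $A\subset B$. For this sweep, if $i<j$ and $w+\{0,e_i,e_j,e_i+e_j\}\subset A$, then $w\in W_{ij}$.

*Proof.* Treat the points of $A$ in decreasing lexicographic order. To treat $v$, repeatedly exchange a step $\sigma\notin S_v$ with an immediately following step $\sigma'\in S_v$, until $S_v$ is an initial segment.

We check that each exchange is a swap. The two directions differ, since $S_v$ is downward closed in each direction. Suppose that $\sigma$ has direction $j$ and $\sigma'$ has direction $i<j$. Then $\sigma$ overtook $\sigma'$ while an earlier point $v'$ was treated, so $\sigma\in S_{v'}$ and $\sigma'\notin S_{v'}$. This gives $v_i>v_i'$ and $v_j<v_j'$. But the first nonzero entry of $v-v'$ is negative, contradicting single-crossing.

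The set $B$ is also single-crossing. Indeed, suppose $v$ is visited no later than $v'$, and that $v_i'>v_i$ and $v_j'<v_j$ for some $i<j$. Then $(j,v_j')$ precedes $(i,v_i)$ on the earlier path and follows it on the later one, which is impossible.

Now let $w$ be as in the statement. Since $w+e_j$ is visited, the steps $(i,w_i)$ and $(j,w_j)$ are swapped at some base $w'$ with $(w'_i,w'_j)=(w_i,w_j)$. The corners of the $(i,j)$-squares at $w$ and at $w'$ all lie in $B$. A difference of two such corners can have any signs in coordinates $i$ and $j$. If $w'_l\ne w_l$ for some $l$, one of these differences would change sign twice. Hence $w'=w$. ∎

Write $\partial_iF(w)=F(w+e_i)-F(w)$.

**Lemma 6.** Let $F:\mathbb Z^n\to[0,\infty)$. For every $v\in B$,
$$F(v)\le n\max_{\gamma_0}F-\sum_{i<j}\ \sum_{\substack{w\in W_{ij}\\ w_i\ge v_i,\ w_j<v_j}}\partial_i\partial_jF(w),\tag{3}$$
where the maximum is over the points visited by $\gamma_0$. If $F$ is nondecreasing in each variable, then
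$$\sum_{i<j}(j-i)\sum_{w\in W_{ij}}\partial_i\partial_jF(w)\le n\sup F.\tag{4}$$

*Proof.* On each path, attach to every step the increment of $F$ along it. A swap of type $(i,j)$ at $w$ adds $\partial_i\partial_jF(w)$ to the increment of the step of direction $i$. It subtracts the same amount from the increment of the step of direction $j$, and changes no other increment.

Let $\Sigma(\gamma)$ be the sum of the increments on $\gamma$ of the steps in $S_v$. On a path $\gamma$ that visits $v$, it equals $F(v)-F(-N,\dots,-N)$. On $\gamma_0$ the sum telescopes in each direction, so
$$F(-N,\dots,-N)+\Sigma(\gamma_0)\le n\max_{\gamma_0}F.$$

Only swaps with exactly one step in $S_v$ change $\Sigma$. Swaps are never undone, and $S_v$ is an initial segment of $\gamma$. So such a swap occurs before $\gamma$ exactly when its step of direction $j$ is the one in $S_v$, that is, when $w_i\ge v_i$ and $w_j<v_j$. It then changes $\Sigma$ by $-\partial_i\partial_jF(w)$. This proves (3).

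For (4), let $\Pi(\gamma)$ be the sum over all steps of the direction times the increment. Then $0\le\Pi\le n\sup F$, and each swap decreases $\Pi$ by $(j-i)\partial_i\partial_jF(w)$. ∎

### 3.2. The entropy estimate

Put $d^{ij}_w=D^i_{w_i}D^j_{w_j}\prod_{l\ne i,j}E^l_{w_l}$. This is $\partial_i\partial_j$ applied to $w\mapsto E_w$.

**Lemma 7.** For every sweep, every $f\ge0$ and every $\lambda>0$,
$$\sum_{i<j}\sum_{w\in W_{ij}}\int_{\{E_wf\le\lambda\}}|d^{ij}_wf|^2\le Cn\lambda^2\int\Psi_1(f/\lambda).$$

*Proof.* Assume $\lambda=1$ and $\int\Psi_1(f)<\infty$. For $c\in\{1,2\}$ put
$$\Phi_c(u)=(c+u)\log(c+u)-c\log c,\qquad H_c(v)=\int\Phi_c(E_vf).$$
By Jensen's inequality, $H_c$ is nondecreasing in each variable and $0\le H_c\le C\int\Psi_1(f)$.

Let $R$ be a box of generation $w$, and bisect it in coordinates $i$ and $j$. Write the averages of $f$ on the four quarters as $m+a\alpha+b\beta+ab\delta$, where $a,b\in\{\pm1\}$. Then $E_wf=m$ and $|d^{ij}_wf|=|\delta|$ on $R$. Put
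$$z_{ab}=c+m+a\alpha+b\beta+ab\delta,\qquad y_{ab}=\frac{(c+m+a\alpha)(c+m+b\beta)}{c+m}.$$
Both arrays are positive and have sum $4(c+m)$. Moreover,
$$z_{ab}-y_{ab}=ab\rho_c,\qquad\text{where }\rho_c=\delta-\frac{\alpha\beta}{c+m}.$$
The contribution of $R$ to $\partial_i\partial_jH_c(w)$ is
$$\frac{|R|}4\sum_{a,b}z_{ab}\log\frac{z_{ab}}{y_{ab}}\ \ge\ \frac{|R|}4\sum_{a,b}\big(\sqrt{z_{ab}}-\sqrt{y_{ab}}\big)^2\ \ge\ 0,$$
because $z\log(z/y)\ge2z-2\sqrt{zy}$. If $m\le1$, all entries are at most $12$, so this contribution is at least $|R|\rho_c^2/48$.

Using both values of $c$ eliminates the product $\alpha\beta$:
$$\delta=(2+m)\rho_2-(1+m)\rho_1.$$
So $\delta^2\le13(\rho_1^2+\rho_2^2)$ when $m\le1$. Summing over $R$ gives
$$\int_{\{E_wf\le1\}}|d^{ij}_wf|^2\le624\,\partial_i\partial_j(H_1+H_2)(w).$$
Now apply (4) to $H_1+H_2$. ∎

### 3.3. Conclusion

Let $f\ge0$ with $\int\Psi_1(f)<\infty$, and take the sweep of Lemma 5. The points visited by $\gamma_0$ form a chain. By Doob's inequality, $f^*=\max_{v\in\gamma_0}E_vf$ satisfies $|\{f^*>\lambda\}|\le\|f\|_1/\lambda$.

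For $\lambda\ge1$ put
$$g_{ij}=\sum_{w\in W_{ij}}\mathbf 1_{\{E_wf\le\lambda\}}\,d^{ij}_wf.$$
The term indexed by $w$ lies in the range of $D^i_{w_i}D^j_{w_j}$, and the pairs $(w_i,w_j)$ are distinct. The terms are therefore orthogonal, and Lemma 7 gives $\|g_{ij}\|_2^2\le C_n\lambda\int\Psi_1(f)$. Also, the subsum over $w_i\ge v_i$, $w_j<v_j$ equals $(1-E^i_{v_i})E^j_{v_j}g_{ij}$.

On $\{\mathcal M_Bf\le\lambda\}$ all the indicators equal $1$. Applying (3) to $F(v)=E_vf(x)$, we get
$$\mathcal M_Bf\le nf^*+2\sum_{i<j}M^iM^jg_{ij}\qquad\text{a.e. on }\{\mathcal M_Bf\le\lambda\}.$$
Chebyshev's inequality now gives
$$|\{\lambda/2<\mathcal M_Bf\le\lambda\}|\le C_n\lambda^{-1}\int\Psi_1(f).$$
Since $B$ is finite, $\mathcal M_Bf$ is finite everywhere. Summing over $\lambda=2,4,8,\dots$ yields $|\{\mathcal M_Af>1\}|\le C_n\int\Psi_1(f)$. Theorem 2 follows by homogeneity. ∎

## 4. Proof of Theorem 1

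By Theorem 2, it suffices to partition $(0,\infty)^2$ into finitely many sets whose images under $\phi=(\phi_i)$ are single-crossing after a permutation of the coordinates. Replacing $\phi_i$ by $\phi_i/(1+\phi_i)$ does not affect this property, so assume that $\phi$ is bounded.

We use the monotonicity theorem and $C^1$ cell decomposition [vdD, Chapters 3 and 7]. They give a finite partition into points, arcs along which each $\phi_i$ is monotone, and open cells
$$U=\{(s,t):s\in I,\ \alpha(s)<t<\beta(s)\}.$$
Here $I$ is an open interval and $\alpha,\beta$ are continuous, with $\beta\equiv\infty$ allowed. We may require the following on each open cell.

- Each $\phi_i$ is $C^1$.
- Each of $\partial_s\phi_i$, $\partial_t\phi_i$ and $\partial_s\phi_i\,\partial_t\phi_j-\partial_t\phi_i\,\partial_s\phi_j$ has constant sign, possibly zero.
- The functions $a_i(s)=\inf_t\phi_i(s,t)$ and $b_i(s)=\sup_t\phi_i(s,t)$, taken over the fibres of $U$, are monotone on $I$.

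On an arc, list the nondecreasing coordinates first. The image is then single-crossing.

On an open cell $U$, a coordinate with $\partial_t\phi_i=0$ is a monotone function of $s$ alone. List the nondecreasing ones first and the decreasing ones last. Between them list the coordinates with $\partial_t\phi_i>0$, in nonincreasing order of $\kappa_i=\partial_s\phi_i/\partial_t\phi_i$. This order is the same throughout $U$.

Take $(s_0,t_0),(s_1,t_1)\in U$. If $s_0=s_1$, the vector $\phi(s_1,t_1)-\phi(s_0,t_0)$ has no sign change. If $s_0<s_1$, we claim that it has no negative entry before a positive one. Only the middle block needs checking. Put $c_l=\phi_l(s_0,t_0)$, and suppose that $i<j$ lie in that block with
$$\phi_i(s_1,t_1)<c_i,\qquad\phi_j(s_1,t_1)>c_j.$$

The inequalities $a_i<c_i$ and $b_j>c_j$ hold at $s_0$ and at $s_1$, hence on $[s_0,s_1]$. On this interval we can therefore define, with $t$ ranging over the fibre of $U$,
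$$\tau_i(s)=\sup\{t:\phi_i(s,t)<c_i\}\in(\alpha(s),\beta(s)],$$
$$\tau_j(s)=\inf\{t:\phi_j(s,t)>c_j\}\in[\alpha(s),\beta(s)).$$
For $l\in\{i,j\}$ and $(s,t)\in U$, the numbers $\phi_l(s,t)-c_l$ and $t-\tau_l(s)$ have the same sign. It follows that $\tau_i$ and $\tau_j$ are continuous maps into $[0,\infty]$. They agree at $s_0$, and $\tau_i(s_1)>t_1>\tau_j(s_1)$.

Let $s_*$ be the last point where they agree, so that $\tau_i>\tau_j$ on $(s_*,s_1]$. Their common value at $s_*$ lies strictly between $\alpha(s_*)$ and $\beta(s_*)$. Near $s_*$, the graph of $\tau_i$ is thus a $C^1$ level curve of $\phi_i$, and
$$\frac d{ds}\phi_j(s,\tau_i(s))=(\kappa_j-\kappa_i)\,\partial_t\phi_j\le0.$$
Hence $\tau_i\le\tau_j$ just to the right of $s_*$, a contradiction. ∎

## 5. Proof of Theorem 3

Call the operator $T$. Constants may depend on $\ell$ and on the Schwartz bounds, but not on $Z$.

The nonzero forms lie in a closed half-plane, and we number them by angle. If $a<b<c$ and $\ell_a(y),\ell_c(y)>0$, then $\ell_b$ is a nonnegative combination of $\ell_a$ and $\ell_c$, so $\ell_b(y)\ge0$. Thus $\ell(\mathbb R^2)$ is single-crossing.

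**Step 1: reduction to tensor products.** Fix $\eta\in C_c^\infty(-1,1)$ with integral $1$, and put $P_l\psi=\eta(x_l)\int\psi\,dx_l$. In the expansion
$$\psi_z=\sum_J\prod_{l\in J}(1-P_l)\prod_{l\notin J}P_l\,\psi_z,$$
only spanning sets $J$ contribute, by (1). So we may assume $\psi_z=(1-P_i)(1-P_j)\psi_z$ for a fixed pair $i<j$ with $\ell_i,\ell_j$ independent.

Cut $\psi_z$ smoothly into a piece near the origin and pieces on the shells $|x|\approx2^h$, $h\ge1$. Expand each piece in a Fourier series on a cube of comparable size, multiply by a tensor-product cutoff, and apply $(1-P_i)(1-P_j)$. The coefficients decay faster than any power of $2^h$ and of the frequency. This gives $\psi_z=\sum_\nu c_\nu\psi_{z,\nu}$ with the following properties.

- The numbers $c_\nu\in(0,1]$ do not depend on $z$, and $\sum_\nu c_\nu^{1/2}<\infty$.
- After an $L^1$-normalized isotropic dilation depending only on $\nu$, each $\psi_{z,\nu}$ is a tensor product of functions supported in $[-1,1]$ with uniformly bounded $C^2$ norms.
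- The $i$th and $j$th factors have mean zero.

Write $T=\sum c_\nu T_\nu$ accordingly. Then
$$\Big\{|Tf|>\sum_\nu c_\nu^{1/2}\Big\}\subset\bigcup_\nu\{|T_\nu f|>c_\nu^{-1/2}\},\qquad \Psi_1(c_\nu^{1/2}u)\le c_\nu^{1/2}\Psi_1(u).$$
The desired estimate is dilation invariant, so it suffices to treat such tensor products.

**Step 2: reference scales.** Let $\Lambda=\{y:\ell_i(y),\ell_j(y)\in\mathbb Z\}$, a lattice in $\mathbb R^2$. Choose $\theta\in[0,1)^n$ with $\theta_i=\theta_j=0$ and $\ell_l(y)+\theta_l\notin\mathbb Z$ for all $y\in\Lambda$ and $l\ne i,j$. For $y\in\Lambda$ put
$$w(y)=\lfloor\ell(y)+\theta\rfloor-e_i-e_j.$$
Near $y$, the map $\lfloor\ell+\theta\rfloor$ takes all four values $w(y)+\{0,e_i,e_j,e_i+e_j\}$. The range of this map is single-crossing.

Send each $z\in Z$ to a nearest point of $\Lambda$. After splitting $T$ into boundedly many sums, this assignment is injective. Then $T=\sum_{w\in W}T_w$ for a finite set $W\subset w(\Lambda)$, and the pairs $(w_i,w_j)$ are distinct. Here $T_w$ is convolution with $\prod_l2^{w_l}\varphi_{w,l}(2^{w_l}x_l)$. The functions $\varphi_{w,l}$ are supported in $[-C,C]$, are bounded in $C^2$, and have mean zero for $l=i,j$.

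Apply Lemmas 5 and 7 to $W+m+\{0,e_i,e_j,e_i+e_j\}$. For every $m\in\mathbb Z^n$, $\lambda\ge1$ and $f\ge0$, we obtain
$$\sum_{w\in W}\int_{\{E_{w+m}f\le\lambda\}}|d^{ij}_{w+m}f|^2\le C\lambda\int\Psi_1(f).\tag{5}$$

**Step 3: Haar expansion.** From now on, $m$ and $m'$ range over the vectors in $\mathbb Z^n$ whose entries outside $\{i,j\}$ are nonnegative. Put
$$Q_{w,m}=D^i_{w_i+m_i}D^j_{w_j+m_j}\prod_{l\ne i,j}Q^l,$$
where $Q^l=E^l_{w_l}$ if $m_l=0$, and $Q^l=D^l_{w_l+m_l-1}$ if $m_l\ge1$. Then $\sum_mQ_{w,m}=1$ on $L^2$ and $Q_{w,m}=Q_{w,m}d^{ij}_{w+m}$. For fixed $m$, the projections $Q_{w,m}$, $w\in W$, are mutually orthogonal.

Let $\omega(a)=2^{-a}$ for $a\ge0$ and $\omega(a)=2^{a/4}$ for $a<0$. Put $\omega(m)=\prod_l\omega(m_l)$. We claim that
$$\|Q_{w,m'}T_wQ_{w,m}\|_{2\to2}\le C\omega(m)\omega(m').\tag{6}$$
The operator is a tensor product. After rescaling, it suffices to consider convolution $S_\varphi$ with one factor $\varphi$ on $\mathbb R$.

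Taking primitives of Haar functions gives $D_a=2^{-a}\frac d{dx}G_a$ with $\|G_a\|_{2\to2}\le1$. So a factor $D_a$ with $a\ge0$, on either side of $S_\varphi$, gains $2^{-a}$ at the cost of one derivative of $\varphi$.

Negative $a$ occur only in coordinates $i$ and $j$, where $\int\varphi=0$. In that case $S_\varphi D_ag$ vanishes except within distance $C$ of the jumps of $D_ag$. Since $D_ag$ is constant on intervals of length $2^{-a-1}$, this gives $\|S_\varphi D_a\|\le C2^{a/2}$. The same bound holds for $D_aS_\varphi$, and with $\varphi'$ in place of $\varphi$. When both indices are negative, take the geometric mean of the two bounds. This proves (6).

**Step 4: truncation.** By linearity and density, we may take $f\ge0$ bounded with compact support. Put
$$g_{w,m}=\mathbf 1_{\{E_{w+m}f\le1/\omega(m)\}}\,d^{ij}_{w+m}f,\qquad G=\sum_m\sum_{w\in W}T_wQ_{w,m}g_{w,m}.$$
Insert $\sum_{m'}Q_{w,m'}=1$ to the left of $T_w$. Orthogonality in $w$, together with (6) and (5), gives
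$$\|G\|_2\le C\sum_{m,m'}\omega(m')\,\omega(m)^{1/2}\Big(\int\Psi_1(f)\Big)^{1/2}\le C\Big(\int\Psi_1(f)\Big)^{1/2}.$$

It remains to bound the measure of $\{Tf\ne G\}$. Let $\mu=\min(m,0)$, taken coordinatewise. Suppose $f$ has average greater than $1/\omega(m)$ on a box of generation $w+m$. Then it has average greater than $1/\omega(\mu)$ on the ancestor of generation $w+\mu$.

The function $Q_{w,m}(d^{ij}_{w+m}f-g_{w,m})$ is supported in the union of these ancestors. Applying $T_w$ enlarges each ancestor by at most a fixed factor $C'$. Hence, up to a null set,
$$\{Tf\ne G\}\subset\bigcup_\mu\{M_{\mathcal S_\mu}f>c/\omega(\mu)\},\qquad\mathcal S_\mu=\{(C'2^{-w_l-\mu_l})_l:w\in W\}.$$
Each $\mathcal S_\mu$ is single-crossing. By Theorem 2, the union has measure at most $C\sum_\mu\omega(\mu)\int\Psi_1(f)$, and this series converges. Therefore $|\{|Tf|>1\}|\le C\int\Psi_1(f)$. ∎

## 6. Proof of Theorem 4

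We use two known results.

**The Lawrence–Varchenko formula** [La, Va]. Let $P=\{h_1,\dots,h_n\ge0\}\subset\mathbb R^k$ be a polytope, with the $h_i$ affine and exactly $k$ of them vanishing at each vertex. Let $c$ be a linear form. For a vertex with vanishing set $I$, write $c=\sum_{i\in I}c_{I,i}\,dh_i$, and assume that all $c_{I,i}\ne0$. Then, off the hyperplanes $\{h_i=0\}$,
$$\mathbf 1_P=\sum_{\text{vertices }I}\ \prod_{i\in I}\big(\mathbf 1_{\{h_i>0\}}-\varepsilon_{I,i}\big),$$
where $\varepsilon_{I,i}=1$ if $c_{I,i}<0$ and $\varepsilon_{I,i}=0$ otherwise.

**The product Chang–Wilson–Wolff inequality** [CWW, Pi, FP]. For $|I|=k$ and $a\in\mathbb Z^I$, put $D^I_a=\prod_{i\in I}D^i_{a_i}$. For $F\in L^2$ and $2\le r<\infty$,
$$\|F\|_r\le(Cr)^{k/2}\Big\|\Big(\sum_a|D^I_aF|^2\Big)^{1/2}\Big\|_r.\tag{7}$$
This is the $k$-fold iterate of the Hilbert-space-valued dyadic inequality with constant $C\sqrt r$.

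### 6.1. Reductions

Monomials plainly satisfy the hypothesis of the theorem. Suppose the sides are polynomials in $k$ parameters. Then each set $J$ of $k+1$ coordinates satisfies a nonzero polynomial relation on $\mathcal S$. At each $r\in\mathcal S$, the two largest terms of that relation are comparable. So $|\nu_J\cdot\log r|\le C$ for some nonzero vector $\nu_J$ supported in $J$, taken from a finite list. Thus $\log r$ is within bounded distance of $V=\bigcap_J\nu_J^\perp$. This space projects onto no $\mathbb R^J$, so $\dim V\le k$.

Under the hypothesis, the set (2) is covered by finitely many sets $\lfloor\ell(\mathbb R^k)\rfloor$ with $\ell:\mathbb R^k\to\mathbb R^n$ affine. It suffices to prove $\|\mathcal M_A\|_{p\to p}\le C_n(p')^k$ for each finite subset $A$ of one of them.

After adding small constants to $\ell$, each $v\in A$ equals $\lfloor\ell(y_v)\rfloor$ for some $y_v$ at which no $\ell_i$ is an integer. This persists under small perturbations, so we may assume that the $d\ell_i$ span.

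Append a coordinate $\ell_{n+1}=-\sum_i\ell_i+\text{const}$, nonintegral at the points $y_v$. The new maximal operator sends $f\otimes\mathbf 1_K$ to $\mathcal M_Af\otimes\mathbf 1_K$ when $K$ is a long dyadic interval, so its norm is at least as large. Rename $n+1$ as $n$ and perturb again. We may now assume:

- the $d\ell_i$ span positively, and any $k$ of them are independent;
- no point lies on $k+1$ of the hyperplanes $\{\ell_i=a\}$, $a\in\mathbb Z$.

Let $B\supset A$ be the set of all values of $\lfloor\ell\rfloor$ off these hyperplanes.

### 6.2. Decomposition into types

For $|I|=k$ and $a\in\mathbb Z^I$, let $y(I,a)$ be the point where $\ell_i=a_i+1$ for all $i\in I$. Define $w(I,a)\in\mathbb Z^n$ to have entries $a_i$ for $i\in I$ and $\lfloor\ell_l(y(I,a))\rfloor$ for $l\notin I$. Moving slightly away from $y(I,a)$ shows that $w(I,a)\in B$.

For $u\in\mathbb Z^n$, the set $P_u=\{\ell_i\ge u_i+1\text{ for all }i\}$ is empty or a simple polytope. Its vertices are the points $y(I,u_I)$ such that $u_l<w_l(I,u_I)$ for all $l\notin I$.

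Fix a linear form $c$ outside the span of any $k-1$ of the $d\ell_i$. The numbers $\varepsilon_{I,i}$ then do not depend on $u$. For $v\in B$, evaluate the Lawrence–Varchenko formula for $P_u$ at a point off the hyperplanes where $\lfloor\ell\rfloor=v$:
$$\prod_{i\le n}\mathbf 1_{u_i<v_i}=\sum_{|I|=k}\ \prod_{i\in I}(\mathbf 1_{u_i<v_i}-\varepsilon_{I,i})\prod_{l\notin I}\mathbf 1_{u_l<w_l(I,u_I)}.$$
Multiply by the projection $\prod_iD^i_{u_i}$ and sum over $u$. On $L^2$ this gives
$$E_v=\sum_{|I|=k}T_IP_{I,v}\qquad(v\in B),\tag{8}$$
where
$$P_{I,v}=\prod_{i\in I}(E^i_{v_i}-\varepsilon_{I,i}),\qquad T_I=\sum_{a\in\mathbb Z^I}D^I_a\prod_{l\notin I}E^l_{w_l(I,a)}.$$
Note that $T_I$ does not depend on $v$, and that $P_{I,v}$ involves only $k$ coordinates.

### 6.3. A bootstrap

For $q>1$ let $\beta(q)=\|\mathcal M_B\|_{q'\to q'}$, so that $\beta(q)\le q^n$. We claim that
$$\beta(2q)\le C_n\,q^{k/2}\beta(q)^{1/2}.\tag{9}$$
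By linearization and duality, it suffices to bound $\|\sum_vE_vg_v\|_{2q}$. Here $(g_v)$ is a finite family, indexed by points of $B$, of nonnegative bounded functions with compact support, and $G=\sum_vg_v$ has $\|G\|_{2q}=1$. By (8),
$$\sum_vE_vg_v=\sum_IT_Ib_I,\qquad b_I=\sum_vP_{I,v}g_v.$$

Fix $I$, and write $b=b_I$ and $w(a)=w(I,a)$. In the variables $x_I$, the function $|D^I_ab|^2$ is constant on boxes of generation $a$. Jensen's inequality therefore gives $|D^I_aT_Ib|^2\le E_{w(a)}|D^I_ab|^2$. By (7) and duality,
$$\|T_Ib\|_{2q}^2\le(Cq)^k\sup_{h\ge0,\ \|h\|_{q'}=1}\ \sum_a\int|D^I_ab|^2\,E_{w(a)}h.\tag{10}$$

Fix $h$ and $\lambda>0$, and put
$$\Omega_\lambda=\{\mathcal M_Bh>\lambda\},\qquad\varphi=\sum_a\mathbf 1_{\{E_{w(a)}h>\lambda\}}D^I_ab.$$
The term indexed by $a$ lies in the range of $D^I_a$ and vanishes outside $\Omega_\lambda$. Up to sign, $P_{I,v}\varphi$ is a subsum of this series, so it also vanishes outside $\Omega_\lambda$. Moreover, $|P_{I,v}\varphi|\le2^k(\prod_{i\in I}M^i)\varphi$. Hence
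$$\|\varphi\|_2^2=\langle b,\varphi\rangle=\sum_v\int g_v\,P_{I,v}\varphi\le4^k\|G\mathbf 1_{\Omega_\lambda}\|_2\|\varphi\|_2.$$
It follows that
$$\sum_a\int_{\{E_{w(a)}h>\lambda\}}|D^I_ab|^2\le16^k\int_{\Omega_\lambda}G^2.$$
Integrating in $\lambda$ bounds the sum in (10) by $16^k\int G^2\mathcal M_Bh\le16^k\beta(q)$. This proves (9).

Let $K_n=\max(2^n,C_n^2)$. The bound $\beta(q)\le K_nq^k$ holds for $1<q\le2$, and by (9) it passes from $q$ to $2q$. This proves the $L^p$ estimate.

### 6.4. The endpoint

This is Yano's extrapolation argument. Let $|\Omega|<\infty$, and put $F_j=\{2^j<|f|\le2^{j+1}\}$ for $j\ge0$. Take $p'=j+2$. For any $K\ge1$, the inequalities of Hölder and Young give
$$\int_\Omega M_{\mathcal S}\mathbf 1_{F_j}\le C(j+2)^k\big(K|F_j|+K^{-j-1}|\Omega|\big).$$
Multiply by $2^{j+1}$, sum over $j$, and fix $K$ large. The part of $f$ where $|f|\le1$ contributes at most $|\Omega|$, so
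$$\int_\Omega M_{\mathcal S}f\le\tfrac32|\Omega|+C\int\Psi_k(|f|).$$
This proves local integrability. Taking $\Omega\subset\{M_{\mathcal S}f>2\}$ gives the weak type estimate. ∎

## 7. Sharpness

Let $\mathcal S=\exp V$, where $V\subset\mathbb R^n$ is a $k$-dimensional subspace. Choose $I$ so that $V$ projects bijectively onto $\mathbb R^I$. Test finite subfamilies of $\mathcal S$ on $g(x_I)\prod_{l\notin I}\mathbf 1_{[-N,N]}(x_l)$ and let $N\to\infty$. Any $L^p$ or weak-type bound for $M_{\mathcal S}$ then passes to the strong maximal operator on $\mathbb R^k$.

For $g=\mathbf 1_{[0,1]^k}$, the strong maximal function is comparable to $\prod_i(1+|x_i|)^{-1}$. So the growth $(p')^k$ cannot be improved, and no weak exponent below $k-1$ is possible. In particular, Theorem 1 is sharp for every two-parameter group to which it applies.

Finally, suppose all boxes in the family have volume $1$. Let $f=2^{nL}\mathbf 1_{(0,2^{-L})^n}$ with $L$ large. There are at least $cL^k$ vectors $r\in\mathcal S$ with all $r_i\ge2^{-L}$ whose base-$2$ logarithms are $1$-separated in the maximum norm. The average of $f$ on each box $\prod_i(0,r_i)$ is $1$. The corners $\prod_i(r_i/2,r_i)$ are disjoint and have measure $2^{-n}$. Hence
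$$|\{M_{\mathcal S}f>1/2\}|\ge cL^k,\qquad\int\Psi_\alpha(2f)\le CL^\alpha.$$
Together with Theorem 4, this shows that the optimal weak exponent is exactly $k$ for every volume-preserving $k$-parameter group of diagonal dilations.
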